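\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Asymptotics of Toeplitz determinants on\\ rectifiable Jordan curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a function $a$ on a rectifiable Jordan curve $\gamma$, let $D_n[a]$ be the $n\times n$ determinant with entries $\frac1{2\pi}\int_\gamma z^j\bar z^k a(z)\,|dz|$. We prove a strong Szeg\H{o} limit theorem for $D_n[e^b]/D_n[1]$ on every rectifiable Jordan curve. It was previously known for curves of class $C^{5+\alpha}$. The formula contains a new factor, which is absent exactly when both sides of $\gamma$ are Smirnov domains. As a consequence we prove Johansson's conjecture that his formula for $D_n[e^b]$ holds for all Weil--Petersson curves and all $b\in H^{1/2}$. We also prove the determinantal case of a conjecture of Johansson and Viklund on the Coulomb gas on a curve with corners.
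\end{abstract}

\section{Introduction}

Let $\gamma\subset\C$ be a rectifiable Jordan curve. For $a\in L^1(\gamma)$ the {\em Toeplitz determinant of $a$ on $\gamma$} is
\[
D_n[a]=\det\Big(\frac1{2\pi}\int_\gamma z^j\bar z^k a(z)\,|dz|\Big)_{j,k=0}^{n-1}.
\]
On the unit circle $\T$ it is the usual Toeplitz determinant. By Andr\'eief's identity,
\begin{equation}\label{gas}
D_n[e^b]/D_n[1]=\E_n\exp\big(b(z_1)+\dots+b(z_n)\big),
\end{equation}
where $\E_n$ refers to the Coulomb gas with density proportional to $\prod_{j<k}|z_j-z_k|^2$ on $\gamma^n$. A dilation by $r$ multiplies $D_n$ by $r^{n^2}$, so we assume throughout that $\gamma$ has logarithmic capacity one.

Let $\Omega_+$ and $\Omega_-$ be the interior and the exterior of $\gamma$. Let $\psi:\{|w|<1\}\to\Omega_+$ and $\phi:\{|w|>1\}\to\Omega_-$ be conformal maps, with $\phi(w)=w+O(1)$ at infinity, and put $\Phi=\phi^{-1}$. A function $b$ on $\gamma$ gives two functions $b^+=b\circ\psi$ and $b^-=b\circ\phi$ on $\T$. In terms of their Fourier coefficients we define
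\[
\cE(b)=\frac12\sum_{k=1}^\infty k\,\big(b^+_kb^+_{-k}+b^-_kb^-_{-k}\big).
\]
For real $b$ this is $1/(8\pi)$ times the Dirichlet integral of the harmonic extension of $b$ to $\Omega_+\cup\Omega_-$.

The derivatives $\psi'$ and $\phi'$ belong to the Hardy spaces $H^1$ and have no zeros. Hence
\[
\psi'=S_+O_+,\qquad \phi'=S_-O_-,
\]
with singular inner functions $S_\pm$ and outer functions $O_\pm$, where $O_-(\infty)>0$. The domain $\Omega_\pm$ is a {\em Smirnov domain} if $S_\pm$ is constant. We put
\[
s_\gamma=\log|S_+\circ\psi^{-1}|\ \text{ in }\Omega_+,\qquad s_\gamma=\log|S_-\circ\Phi|\ \text{ in }\Omega_-.
\]
We can now state our main theorem.

\begin{theorem}\label{t1}
Let $\gamma$ be any rectifiable Jordan curve. Let $b:\C\to\C$ be a compactly supported Lipschitz function whose distributional Laplacian is in $L^p$ for some $p>1$. Then
\begin{equation}\label{main}
\frac{D_n[e^b]}{D_n[1]}\sim\exp\Big(nb^-_0+\cE(b)+\frac1{4\pi}\int_\C s_\gamma\,\Delta b\,dA\Big)\quad\text{as }n\to\infty.
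\end{equation}
The integral vanishes for all such $b$ if and only if both $\Omega_+$ and $\Omega_-$ are Smirnov domains.
\end{theorem}

After multiplication by a cutoff, every function that is $C^2$ near $\gamma$ is admissible. Both sides of an Ahlfors regular curve are Smirnov domains \cite[Ch.~7]{Po}. Thus the integral is absent for Lipschitz and chord-arc curves, and for piecewise smooth curves with corners or cusps. Rectifiable curves bounding non-Smirnov domains do exist \cite[Ch.~10]{Du}.

The other two theorems concern the determinants themselves. Write
\[
\log\frac{\phi(v)-\phi(w)}{v-w}=-\sum_{k,l\ge1}a_{kl}v^{-k}w^{-l},
\]
and let $B=(\sqrt{kl}\,a_{kl})$ be the Grunsky operator. A quasicircle is a {\em Weil--Petersson curve} if $B$ is Hilbert--Schmidt. By $H^{1/2}$ we denote the space of $f\in L^2(\T)$ with $\sum|k||f_k|^2<\infty$.

\begin{theorem}\label{t2}
Let $\gamma$ be a Weil--Petersson curve, and let $b:\gamma\to\C$ satisfy $b^-\in H^{1/2}$. Then
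\begin{equation}\label{wp}
D_n[e^b]\sim\det(I-B^*B)^{-1/2}\exp\big(nb_0^-+\cE(b)\big).
\end{equation}
\end{theorem}

\begin{theorem}\label{t3}
Let $\gamma$ consist of finitely many analytic arcs meeting at interior angles $\pi\alpha_j$, $0<\alpha_j<2$. Then
\[
\log D_n[1]=\frac1{12}\sum_j\Big(\alpha_j+\frac1{\alpha_j}-2\Big)\log n+O\big(\sqrt{\log n}\big).
\]
\end{theorem}

All three proofs are completed in Section \ref{s6}.

Formula (\ref{main}), without the integral, is due to Johansson for curves of class $C^{10+\alpha}$ \cite{Jo1}. In \cite{Jo2} he proved (\ref{wp}) for curves of class $C^{5+\alpha}$. He also showed that for $b=0$ it holds exactly for Weil--Petersson curves, and he conjectured Theorem \ref{t2}. He writes $\cE$ in terms of $B$, and we check in Section \ref{s6} that the two forms agree. Analogues of (\ref{main}) at arbitrary inverse temperature $\beta$ were obtained for $C^{9+\alpha}$ curves by Courteaut and Johansson \cite{CJ}, who identified $\cE$ as a Dirichlet integral. Johansson and Wolfs \cite{JW} recently treated $C^{7+\alpha}$ curves in an external field, and they point out the problem of finding optimal conditions.

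Theorem \ref{t3} is the case $\beta=2$ of a conjecture of Johansson and Viklund \cite[Sect.~1.3]{JV}, who proved the corresponding statement for area measure on $\Omega_+$. We treat only $\beta=2$, and we do not claim that the condition on $b$ in Theorem \ref{t1} is optimal.

Our method comes from the work of Basor and Ehrhardt on Bessel operators \cite{BE}, which builds on \cite{Eh1}. Their idea is to divide the determinant by the exponential of a trace. The quotient can be handled in a Banach algebra of sequences as soon as the operators are close to a model in the Hilbert--Schmidt sense, and the trace is computed separately. The same normalization is used on the line and the circle in \cite{BD,DK}.

On a rough curve the natural measure of the distance to the circle, the operator $B$, need not even be compact. We therefore compare only commutators, and we compare them with the sum of two circle models, one for each side of $\gamma$. The key observation is that the area theorem makes the Hilbert--Schmidt norms balance exactly (Proposition \ref{pHS}). This gives the regularized limit, and with it a central limit theorem, for all Lipschitz functions $b$ (Theorem \ref{treg}).

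\section{Function theoretic preliminaries}

The spaces $L^2(\gamma)$ and $L^2(\T)$ are taken with respect to $|dz|/2\pi$, and $\|\cdot\|$ is their norm. Let $\cP_n$ be the space of polynomials of degree less than $n$. Let $p_n$ be the monic orthogonal polynomial of degree $n$ in $L^2(\gamma)$, so that $\|p_n\|^2=D_{n+1}[1]/D_n[1]$. We put $d(z)=\dist(z,\gamma)$. The letters $C$ and $c$ denote positive constants independent of $n$.

The maps $\psi$ and $\phi$ extend to homeomorphisms of the closed domains. They are absolutely continuous on $\T$, and their derivatives along $\T$ are given a.e.\ by the boundary values of $\psi'$ and $\phi'$, which are nonzero a.e.\ \cite{Du,Po}.

This section supplies two auxiliary facts. The first is Szeg\H{o}'s asymptotic formula for $p_n$. It is classical for smooth curves \cite{Sz,Wi69}; see \cite{BEZ,MRW} for recent work on extremal polynomials under weaker smoothness assumptions. We need it for all rectifiable curves, so we include a proof. The second is a bound for the polynomial approximation of $1/(z-\zeta)$. As is usual in such problems (see, e.g., \cite{An}), we work on level curves $|\Phi|=R$ with $R-1$ of order $1/n$.

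\subsection{An estimate on level curves}

Koebe's theorem, applied to $\phi$ and to $\Phi$, and Bieberbach's bound for the second coefficient give, for $|w|>1$,
\begin{equation}\label{koebe}
\frac14\le\frac{d(\phi(w))}{(|w|-1)|\phi'(w)|}\le4,\qquad
\Big|\frac{\phi''(w)}{\phi'(w)}\Big|\le\frac4{|w|-1}.
\end{equation}
For $1<R\le2$, an integer $N\ge3$ and a positive measure $\mu$ on $\gamma$, define
\begin{equation}\label{kh}
k(\theta,x)=\frac{(R-1)^N|\phi'(Re^{i\theta})|^{N+1}}{|\phi(Re^{i\theta})-x|^{N+1}},\qquad
h(\theta)=\int k(\theta,x)\,d\mu(x).
\end{equation}

\begin{lemma}\label{llevel}
For every interval $J$ with $R-1\le|J|\le2\pi$,
\[
\int_J\sqrt{h(\theta)}\,d\theta\le C_N\sqrt{|J|\,\mu(\gamma)},
\]
where $C_N$ depends only on $N$.
\end{lemma}

\begin{proof}
Put $\delta=R-1$ and use the variable $s=\theta/\delta$. Then $J$ becomes an interval $J'$ with $|J'|\ge1$, which we may take to be closed. Write $z(s)=\phi(Re^{i\theta})$ and $\rho(s)=\delta|\phi'(Re^{i\theta})|$. For any $x\in\C$ let
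\[
r_x(s)=\rho(s)+|z(s)-x|,\qquad u_x(s)=\big(\rho(s)/r_x(s)\big)^4.
\]
If $x\in\gamma$, then $\rho(s)\le4|z(s)-x|$, and hence $\delta k(\theta,x)\le C_Nu_x(s)$. So it suffices to show that $g(s)=\int u_x(s)\,d\mu(x)$ satisfies
\begin{equation}\label{goal}
\int_{J'}\sqrt{g(s)}\,ds\le C\sqrt{|J'|\,\mu(\gamma)}.
\end{equation}

We use two consequences of (\ref{koebe}), valid for $s,s'\in J'$ and $r>0$:
\begin{equation}\label{two}
r_x(s')\le C(1+|s-s'|)^9\,r_x(s),\qquad
\int_{\{s\in J':\,r_x(s)\le r\}}\rho(s)^2\,ds\le Cr^2.
\end{equation}
For the first, join $Re^{i\theta}$ to $Re^{i\theta'}$ by two radial segments and an arc of radius $R+|\theta-\theta'|$. This path has length at most $C\delta|s-s'|$. Integrating $\phi''/\phi'$ shows that $|\phi'|\le C(1+|s-s'|)^8\rho(s)/\delta$ on it. For the second, consider the segments $\{te^{i\theta}:R\le t\le R+\delta\}$ with $r_x(s)\le r$. On each of them $|\phi'|$ is comparable to $\rho(s)/\delta$. The image of their union therefore lies in a disc of radius $Cr$ about $x$, and its area is comparable to the integral.

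Now introduce the weight $m(s)=\int_{J'}u_{z(s')}(s)\,ds'$. We claim that
\begin{equation}\label{claim}
\int_{J'}u_x(s)\,m(s)^{-1/2}\,ds\le C\qquad\text{for all }x\in\C.
\end{equation}
Let $r_0=r_x(s_0)$ be the minimum of $r_x$ on $J'$. For $j\ge0$ put
\[
A_j=\{s\in J':2^jr_0\le r_x(s)<2^{j+1}r_0\},\qquad B_j=\{s'\in J':|s'-s_0|\le2^{j/9}\}.
\]
If $A_j$ is not empty, then (\ref{two}) and $|J'|\ge1$ give $|J'|\ge c2^{j/9}$, and so $|B_j|\ge c2^{j/9}$. For $s\in A_j$ and $s'\in B_j$ we have, again by (\ref{two}),
\[
r_{z(s')}(s)\le r_x(s)+r_x(s')\le Cr_x(s).
\]
Thus $m\ge c2^{j/9}u_x$ on $A_j$, and
\[
\int_{A_j}u_x\,m^{-1/2}\,ds\le C2^{-j/18}\int_{A_j}\frac{\rho^2}{r_x^2}\,ds\le C2^{-j/18}.
\]
Summing over $j$ proves (\ref{claim}).

Taking $x=z(s')$ in (\ref{claim}) and integrating over $s'\in J'$ gives $\int_{J'}m^{1/2}\,ds\le C|J'|$. Integrating (\ref{claim}) against $\mu$ gives $\int_{J'}g\,m^{-1/2}\,ds\le C\mu(\gamma)$. The Cauchy--Schwarz inequality yields (\ref{goal}).
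\end{proof}

\subsection{Orthogonal polynomials and Cauchy transforms}

Let $\nu$ be a complex measure on $\gamma$ that annihilates $\cP_n$, and let $3\le N\le n$. Put
\[
F(z)=\int\frac{d\nu(x)}{z-x},\qquad H(w)=n^{-N}w^{n+N+1}\phi'(w)^{N+1}F^{(N)}(\phi(w)).
\]
Since $F(z)=z^{-n-1}\int x^nd\nu+O(z^{-n-2})$, the function $H$ is analytic for $|w|>1$, including infinity. Take $R=1+N/n$ and $\mu=|\nu|$ in (\ref{kh}). Differentiating under the integral and using $R^n\le e^N$, we get
\begin{equation}\label{H}
|H(\infty)|\ge\Big|\int x^n\,d\nu\Big|,\qquad
|H(Re^{i\theta})|\le R^{N+1}\,\frac{e^NN!}{N^N}\,h(\theta).
\end{equation}

\begin{proposition}\label{pSz}
As $n\to\infty$ we have $\|p_n\|^2\to O_-(\infty)$, and the functions
\[
f_n(w)=w^{-n}p_n(\phi(w))\sqrt{O_-(w)}
\]
converge to the constant $\sqrt{O_-(\infty)}$ in the Hardy space $H^2$ of $\{|w|>1\}$.
\end{proposition}

\begin{proof}
The function $f_n$ is in $H^2$, has norm $\|p_n\|$, and equals $\sqrt{O_-(\infty)}$ at infinity. Hence $\|f_n-f_n(\infty)\|^2=\|p_n\|^2-O_-(\infty)$. It suffices to prove that $\limsup\|p_n\|^2\le O_-(\infty)$.

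Take $d\nu=\overline{p_n}\,|dz|/(2\pi\|p_n\|)$, so that $\int x^nd\nu=\|p_n\|$. Fix $N\ge3$, a number $0<\eps<1$, and a positive continuous function $q$ on $\gamma$. Write $q_\theta=q(\phi(e^{i\theta}))$. Note that $\int q\,d|\nu|\le\|q\|$ and $|\nu|(\gamma)\le\|1\|$.

By Egorov's theorem there is a set $E\subset[0,2\pi]$ of measure $2\pi(1-\eps)$ on which $|\phi'(e^{i\theta})|$ is bounded above and away from zero, and on which the limits
\[
\lim_{r\downarrow1}\phi'(re^{i\theta})=\lim_{\T\ni v\to e^{i\theta}}\frac{\phi(v)-\phi(e^{i\theta})}{v-e^{i\theta}}=\phi'(e^{i\theta})
\]
are uniform. For $v\in\T$, both $R-1$ and $|v-e^{i\theta}|$ are at most $|Re^{i\theta}-v|$. Therefore, uniformly for $\theta\in E$,
\[
k(\theta,\phi(v))=(1+o(1))\frac{(R-1)^N}{|Re^{i\theta}-v|^{N+1}}\qquad\text{as }R\to1,\ |v-e^{i\theta}|\to0.
\]
If $\theta\in E$ and $|v-e^{i\theta}|$ is bounded below, then $k(\theta,\phi(v))\to0$ uniformly as $R\to1$, because $\phi$ is a homeomorphism. It follows that, as $n\to\infty$ and uniformly in $x\in\gamma$,
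\[
\int_Eq_\theta\,k(\theta,x)\frac{d\theta}{2\pi}\le(c_N+o(1))\,q(x),\qquad
c_N=\frac1{2\pi}\int_\R\frac{du}{(1+u^2)^{(N+1)/2}}.
\]
We integrate this against $|\nu|$. Together with Lemma \ref{llevel} we obtain
\[
\int_Eq_\theta h(\theta)\frac{d\theta}{2\pi}\le(c_N+o(1))\|q\|,\qquad
\int_0^{2\pi}\sqrt{q_\theta h(\theta)}\,\frac{d\theta}{2\pi}\le C_{N,q},
\]
where $C_{N,q}$ does not depend on $\eps$. Jensen's inequality, applied separately on $E$ and on its complement, gives
\[
\int_0^{2\pi}\log\big(q_\theta h(\theta)\big)\frac{d\theta}{2\pi}
\le(1-\eps)\log\frac{(c_N+o(1))\|q\|}{1-\eps}+2\eps\log\frac{C_{N,q}}{\eps}.
\]
Now use (\ref{H}) and the subharmonicity of $\log|H|$. Letting $n\to\infty$ and then $\eps\to0$, we find
\[
\limsup_{n\to\infty}\|p_n\|\le\frac{e^NN!}{N^N}\,c_N\,\|q\|\exp\Big(-\int_0^{2\pi}\log q_\theta\,\frac{d\theta}{2\pi}\Big).
\]
As $N\to\infty$ we have $e^NN!/N^N\sim\sqrt{2\pi N}$ and $c_N\sim1/\sqrt{2\pi N}$, so these two factors can be dropped. By bounded convergence the resulting inequality extends to measurable $q$ with $\log q$ bounded. We have $\|q\|^2=\int q_\theta^2|\phi'|\,d\theta/2\pi$. If $\log q_\theta$ runs through the truncations of $-\frac12\log|\phi'(e^{i\theta})|$, the right side tends to $\exp(\frac12\int\log|\phi'|\,d\theta/2\pi)=\sqrt{O_-(\infty)}$.
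\end{proof}

\begin{proposition}\label{papprox}
For $\zeta$ in any fixed bounded subset of $\Omega_-$ and all $n$,
\[
\dist_{L^2(\gamma)}\big((z-\zeta)^{-1},\cP_n\big)\le\frac{C}{d(\zeta)\,|\Phi(\zeta)|^{n}}.
\]
\end{proposition}

\begin{proof}
By duality it suffices to prove this bound for $|F(\zeta)|$, where $\nu$ annihilates $\cP_n$ and $|\nu|(\gamma)=1$. Put $w_0=\Phi(\zeta)$ and $\eps=|w_0|-1$. If $n<32$ or $\eps<6/n$, the trivial bound $|F|\le1/d$ is enough. So assume the contrary, and take $N=3$.

Let $|w|\ge|w_0|$ and $\eta=\min(1,|w|-1)$. The Poisson kernel of the exterior of the circle of radius $R=1+3/n$ at the point $w$ is at most $C\eta/(\eta^2+(\theta-\arg w)^2)$ for $|\theta-\arg w|\le\pi$. The function $|H|^{1/2}$ is subharmonic. Applying (\ref{H}) and Lemma \ref{llevel} to the intervals $|\theta-\arg w|\le\min(2^j\eta,\pi)$, we get
\[
|H(w)|^{1/2}\le C\sum_{j\ge0}\frac{\sqrt{2^j\eta}}{4^j\eta}\le C\eta^{-1/2}.
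\]
Since $\eps$ is bounded, $\eta\ge c\eps$. Hence
\[
|F'''(\phi(w))|\le Cn^3\eps^{-1}|\phi'(w)|^{-4}|w|^{-n}.
\]
We insert this in $F(\zeta)=-\frac12\int_\zeta^\infty(z-\zeta)^2F'''(z)\,dz$, taken along $z=\phi(w)$, $w=(1+u)w_0$, $u\ge0$. On this path $(|w|-1)/\eps\le1+nu$. So (\ref{koebe}) gives
\[
|\phi'(w)/\phi'(w_0)|^{\pm1}\le(1+nu)^4,\qquad |z-\zeta|\le Cu(1+nu)^4|\phi'(w_0)|.
\]
Consequently,
\[
|F(\zeta)|\le\frac{C|w_0|^{-n}}{\eps|\phi'(w_0)|}\int_0^\infty n^3u^2(1+nu)^{28}(1+u)^{-n}\,du.
\]
The integral is bounded in $n$, because $(1+u)^n\ge(1+nu/32)^{32}$. Finally, $\eps|\phi'(w_0)|\ge d(\zeta)/4$.
\end{proof}

\section{The algebraic framework}

\subsection{Two models on the unit circle}

Let $P_n$ be the orthogonal projection of $L^2(\gamma)$ onto $\cP_n$, and let $Q_n=I-P_n$. With $M(a)$ denoting multiplication by $a$, put $T_n(a)=P_nM(a)P_n$. Its determinant on $\cP_n$ is
\[
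\det T_n(a)=D_n[a]/D_n[1].
\]
On $L^2(\T)$ let $P$ be the projection onto the Hardy space of the disc, and let $Q=I-P$. Define unitary operators $U,W_n:L^2(\gamma)\to L^2(\T)$ by
\[
Uf=(f\circ\psi)\sqrt{O_+},\qquad W_nf=w^{-n}(f\circ\phi)\sqrt{O_-}.
\]
They satisfy $UM(a)U^*=M(a^+)$ and $W_nM(a)W_n^*=M(a^-)$.

\begin{lemma}\label{lstrong}
As $n\to\infty$, $UP_nU^*\to P$ and $W_nP_nW_n^*\to Q$ strongly, and $V_n:=UW_n^*\to0$ weakly.
\end{lemma}

\begin{proof}
By Walsh's theorem \cite{Ga}, the polynomials in $\psi$ are uniformly dense in the disc algebra. Since $\sqrt{O_+}$ is outer, the increasing spaces $U\cP_n$ have dense union in $H^2$. This gives the first limit.

By Proposition \ref{pSz}, $W_np_{n+k}/\|p_{n+k}\|\to w^k$ in $L^2(\T)$ for each fixed $k\in\mathbb Z$. Moreover, $P_np_{n+k}$ equals $p_{n+k}$ for $k<0$ and $0$ for $k\ge0$. This gives the second limit. The third follows from $V_n=UW_0^*M(w^n)$ and the Riemann--Lebesgue lemma.
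\end{proof}

We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. If $K$ and $L$ are Hilbert--Schmidt, then
\begin{equation}\label{cross}
\|KV_nL\|_1\to0,\qquad\|KV_n^*L\|_1\to0.
\end{equation}
For operators of rank one this is the weak convergence of $V_n$, and the general case follows by density.

\subsection{Hilbert--Schmidt estimates for commutators}

We use the following inequality of Kittaneh \cite{Ki}. If $Z$ is a normal operator, $a$ is Lipschitz on its spectrum and $X$ is bounded, then
\begin{equation}\label{lip}
\|[X,a(Z)]\|_2\le\Lip(a)\,\|[X,Z]\|_2.
\end{equation}
Lipschitz always refers to the Euclidean distance. We take $Z=M(z)$ on $L^2(\gamma)$.

\begin{proposition}\label{pHS}
Let $a$ be Lipschitz on $\gamma$. Then $a^\pm\in H^{1/2}$, $\|[P_n,M(a)]\|_2\le C\Lip(a)$, and
\[
[P_n,M(a)]=U^*[P,M(a^+)]U+W_n^*[Q,M(a^-)]W_n+C_n,\qquad\|C_n\|_2\to0.
\]
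\end{proposition}

\begin{proof}
Recall that $\|[P,M(f)]\|_2^2=\sum|k||f_k|^2$. We may apply (\ref{lip}) with $X$ equal to $P_n$, $U^*PU$, $W_n^*QW_n$ and $P_n-U^*PU-W_n^*QW_n$. Hence it suffices to treat $a(z)=z$.

Put $X_n=[P_n,Z]$, $Y_+=[P,M(\psi)]$ and $Y_-=[Q,M(\phi)]$. Let $A$ be the area of $\Omega_+$. The curve has area zero, so the area theorem gives
\[
\|Y_+\|_2^2=\sum_{k\ge1}k|\psi_k|^2=\frac A\pi,\qquad
\|Y_-\|_2^2=1+\sum_{k\ge1}k|\phi_{-k}|^2=2-\frac A\pi.
\]
Since $Z$ is normal, $\|Z^*P_n\|_2^2=\|ZP_n\|_2^2$. Subtracting $\|P_nZP_n\|_2^2$ gives $\|P_nZQ_n\|_2=\|Q_nZP_n\|_2$. The operator $Q_nZP_n$ maps $p_{n-1}$ to $p_n$ and vanishes on the orthogonal complement of $p_{n-1}$. By Proposition \ref{pSz},
\begin{equation}\label{balance}
\|X_n\|_2^2=2\,\frac{\|p_n\|^2}{\|p_{n-1}\|^2}\longrightarrow2=\|Y_+\|_2^2+\|Y_-\|_2^2.
\end{equation}
By Lemma \ref{lstrong}, $UX_nU^*\to Y_+$ and $W_nX_nW_n^*\to Y_-$ strongly. These sequences are bounded in the Hilbert space of Hilbert--Schmidt operators, so they also converge weakly in that space. Together with (\ref{cross}) this gives
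\[
\langle X_n,U^*Y_+U\rangle\to\|Y_+\|_2^2,\qquad
\langle X_n,W_n^*Y_-W_n\rangle\to\|Y_-\|_2^2,
\]
and $\langle U^*Y_+U,W_n^*Y_-W_n\rangle\to0$. Expanding the square and using (\ref{balance}), we obtain
\[
\|X_n-U^*Y_+U-W_n^*Y_-W_n\|_2^2\to0.\qedhere
\]
\end{proof}

\subsection{A Banach algebra of sequences and two ideals}

The next definitions are adapted from \cite{BE,Eh1}. On the circle, sequences with two correction terms go back to Widom \cite{Wi76} and Silbermann (see \cite{BS}).

Let $\cF$ be the set of bounded sequences $\{A_n\}$ of operators on $L^2(\gamma)$ such that $UA_nU^*$, $W_nA_nW_n^*$ and their adjoints converge strongly. Denote the limits of $UA_nU^*$ and $W_nA_nW_n^*$ by $A_+$ and $A_-$. With the supremum norm $\cF$ is a Banach algebra, and the maps $\{A_n\}\mapsto A_\pm$ are continuous unital homomorphisms. By Lemma \ref{lstrong}, $\{T_n(a)\}\in\cF$ for bounded $a$, with limits $PM(a^+)P$ and $QM(a^-)Q$.

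For $j=1,2$ let $\cJ_j$ be the set of sequences
\begin{equation}\label{J}
A_n=U^*KU+W_n^*LW_n+C_n,
\end{equation}
where $K$, $L$ and all $C_n$ have finite norm $\|\cdot\|_j$, and $\|C_n\|_j\to0$.

\begin{lemma}\label{lideal}\mbox{}
\begin{itemize}
\item[(a)] $\cJ_1$ and $\cJ_2$ are two-sided ideals of $\cF$, and $\cJ_2\cJ_2\subset\cJ_1$. In (\ref{J}) we have $K=A_+$ and $L=A_-$.
\item[(b)] $\cJ_1$ is complete in the norm $\sup_n\|A_n\|_1$.
\item[(c)] If $\{A_n\}\in\cJ_1$, then $\det(I+A_n)\to\det(I+A_+)\det(I+A_-)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a): Since $K$ and $L$ are compact, $V_nLV_n^*$, $V_n^*KV_n$ and their adjoints tend strongly to zero. So (\ref{J}) belongs to $\cF$ and has the limits $K$ and $L$. If $\{B_n\}\in\cF$, then $(UB_nU^*)K\to B_+K$ and $K(UB_nU^*)\to KB_+$ in the norm $\|\cdot\|_j$, and similarly for $L$. Hence $\cJ_j$ is an ideal. In a product of two elements of $\cJ_2$, the mixed terms tend to zero in trace norm by (\ref{cross}).

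(b): By (a), $\|K\|_1$ and $\|L\|_1$ are at most $\sup_n\|A_n\|_1$. Thus each of the three components of a Cauchy sequence converges.

(c): By (\ref{cross}), $I+A_n$ differs from $(I+U^*KU)(I+W_n^*LW_n)$ by $o(1)$ in trace norm.
\end{proof}

\section{Asymptotics of the regularized determinant}

Let $T(f)=PM(f)P$ be the Toeplitz operator on $H^2$. The following known formula \cite{Eh2} is the discrete version of one in \cite[Sect.~5.2]{BE}. We recall the proof.

\begin{lemma}\label{lpincus}
If $f\in C(\T)\cap H^{1/2}$, then $\det T(e^f)e^{-T(f)}=\exp\big(\frac12\sum_{k\ge1}kf_kf_{-k}\big)$.
\end{lemma}

\begin{proof}
Ehrhardt's generalization of Pincus' formula \cite{Eh2} states that
\[
\det e^Xe^Ye^{-X-Y}=\exp\big(\tfrac12\tr[X,Y]\big)
\]
for bounded $X$ and $Y$ with trace class commutator. For a trigonometric polynomial $f$ take $X=T(Qf)$ and $Y=T(Pf)$. Then $e^Xe^Y=T(e^f)$ and $\tr[X,Y]=\sum_{k\ge1}kf_kf_{-k}$, which gives the assertion. In general, differentiation in $t$ shows that
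\[
T(e^f)e^{-T(f)}-I=\int_0^1PM(e^{tf})QM(f)P\,e^{-tT(f)}\,dt.
\]
The right side is continuous from the Banach algebra $C(\T)\cap H^{1/2}$ to the trace class. It remains to approximate $f$ by its Fej\'er means.
\end{proof}

\begin{theorem}\label{treg}
For every rectifiable Jordan curve $\gamma$ and every Lipschitz function $b:\gamma\to\C$,
\[
\lim_{n\to\infty}\frac{\det T_n(e^b)}{e^{\tr T_n(b)}}=e^{\cE(b)}.
\]
\end{theorem}

\begin{proof}
For Lipschitz $a$ we have
\[
T_n(ab)-T_n(a)T_n(b)=-P_n[P_n,M(a)][P_n,M(b)].
\]
By Proposition \ref{pHS} and Lemma \ref{lideal}(a), this sequence is in $\cJ_1$ and has norm at most $C\Lip(a)\Lip(b)$. Now consider
\begin{align*}
A_n&=T_n(e^b)e^{-T_n(b)}-P_n\\
&=\int_0^1\big(T_n(e^{tb}b)-T_n(e^{tb})T_n(b)\big)\,e^{-tT_n(b)}\,dt.
\end{align*}
The map $t\mapsto e^{tb}$ is continuous in the Lipschitz norm, and $t\mapsto\{e^{-tT_n(b)}\}$ is continuous in $\cF$. So the integrand is a continuous function of $t$ with values in $\cJ_1$, and $\{A_n\}\in\cJ_1$ by Lemma \ref{lideal}(b).

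We apply the two homomorphisms to the definition of $A_n$. This gives
\[
\det(I+A_+)=\det T(e^{b^+})e^{-T(b^+)}.
\]
After conjugation with the flip $f(w)\mapsto w^{-1}f(1/w)$, the determinant $\det(I+A_-)$ is the same expression for the symbol $b^-(1/w)$. Since $\det(I+A_n)=\det T_n(e^b)\,e^{-\tr T_n(b)}$, the theorem follows from Lemmas \ref{lideal}(c) and \ref{lpincus}.
\end{proof}

In the Coulomb gas, $\tr T_n(b)$ is the mean of $\sum b(z_j)$. Applying Theorem \ref{treg} to $itb$ shows that, for real Lipschitz $b$, the centered sum converges in law to a Gaussian with variance $2\cE(b)$.

\section{Remaining calculations}

\subsection{Evaluation of the trace}

\begin{proposition}\label{ptrace}
The function $s_\gamma$ is in $L^q_{\rm loc}(\C)$ for all $q<\infty$. For $b$ as in Theorem \ref{t1},
\[
\tr T_n(b)=nb_0^-+\frac1{4\pi}\int_\C s_\gamma\,\Delta b\,dA+o(1).
\]
\end{proposition}

\begin{proof}
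For $\zeta\notin\gamma$ put $\ell_\zeta(z)=\log|z-\zeta|$. The mean of $\ell_\zeta\circ\phi$ over $\T$ is $G(\zeta)$, where $G=\log|\Phi|$ in $\Omega_-$ and $G=0$ in $\Omega_+$. Define
\[
u_n(\zeta)=\tr T_n(\ell_\zeta)-nG(\zeta).
\]
Since $b=\frac1{2\pi}\int\ell_\zeta\,\Delta b(\zeta)\,dA(\zeta)$, Fubini's theorem gives
\begin{equation}\label{pot}
\tr T_n(b)-nb_0^-=\frac1{2\pi}\int_\C u_n\,\Delta b\,dA.
\end{equation}
We find a majorant for $u_n$ and then its pointwise limit.

Let $\kappa_n(\zeta)=\max\{|p(\zeta)|^2:p\in\cP_{n+1},\ \|p\|=1\}$. Writing the determinants as Gram determinants of powers of $z-\zeta$, we get
\begin{equation}\label{gram}
\det T_n(e^{2\ell_\zeta})=\|p_n\|^2\kappa_n(\zeta),\qquad
\det T_n(e^{-2\ell_\zeta})=\frac{\|Q_{n-1}(z-\zeta)^{-1}\|^2}{\|p_{n-1}\|^2}.
\end{equation}

{\em The majorant.} Let $\zeta$ range over a bounded set. For $p\in\cP_{n+1}$, the functions $(p\circ\psi)\sqrt{\psi'}$ and $w^{-n}(p\circ\phi)\sqrt{\phi'}$ belong to the respective spaces $H^2$ and have norm $\|p\|$. The bound for point evaluations in $H^2$ and Koebe's theorem give
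\[
\kappa_n(\zeta)\le Ce^{2nG(\zeta)}/d(\zeta).
\]
We also have
\[
\|Q_{n-1}(z-\zeta)^{-1}\|\le Ce^{-nG(\zeta)}/d(\zeta).
\]
This is trivial in $\Omega_+$ and follows from Proposition \ref{papprox} in $\Omega_-$. The norms $\|p_n\|$ are bounded above and below by Proposition \ref{pSz}. By (\ref{gas}) and Jensen's inequality, $\tr T_n(f)\le\log\det T_n(e^f)$ for real $f$. Taking $f=\pm2\ell_\zeta$ and using (\ref{gram}), we conclude that
\begin{equation}\label{major}
|u_n(\zeta)|\le C\big(1+|\log d(\zeta)|\big).
\end{equation}
For $\delta\le1$ the $\delta$-neighborhood of a rectifiable curve has area at most $C\delta$. So the right side is in $L^q_{\rm loc}$ for all $q<\infty$.

{\em The limit in $\Omega_+$.} Let $\zeta=\psi(w)$. Since $\cE(-f)=\cE(f)$, Theorem \ref{treg} shows that the first determinant in (\ref{gram}) divided by the second is asymptotic to $e^{4u_n(\zeta)}$. By Lemma \ref{lstrong},
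\[
\kappa_n(\zeta)\to\frac1{(1-|w|^2)|O_+(w)|}
\]
and
\[
\|Q_n(z-\zeta)^{-1}\|^2\to\Big\|Q\frac{\sqrt{O_+}}{\psi-\zeta}\Big\|^2=\frac{|O_+(w)|}{|\psi'(w)|^2(1-|w|^2)}.
\]
Here we used that $Q$ picks out the principal part at the simple pole $w$. Hence $e^{4u_n(\zeta)}\to O_-(\infty)^2|S_+(w)|^2$, that is,
\begin{equation}\label{ulim}
u_n(\zeta)\to\tfrac12s_\gamma(\zeta)+\tfrac12\log O_-(\infty).
\end{equation}

{\em The limit in $\Omega_-$.} Let $\zeta=\phi(w)$, and let $f(z)$ be a branch of $\log(\zeta-z)$ analytic near $\overline{\Omega_+}$. Then $f^+_{-k}=0$ for $k\ge1$. Moreover,
\[
f^-(v)=\log(w-v)+g(v),\qquad g(v)=\log\frac{\phi(w)-\phi(v)}{w-v},
\]
where $g$ is analytic for $|v|>1$, continuous up to $\T$, and zero at infinity. Thus $f_k^-=-w^{-k}/k$ and $f^-_{-k}=g_{-k}$ for $k\ge1$. It follows that
\[
\cE(f)=-\tfrac12g(w)=-\tfrac12\log\phi'(w).
\]
By Heine's formula $\det T_n(e^f)=p_n(\zeta)$. Taking absolute values in Theorem \ref{treg}, we get
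\[
u_n(\zeta)=\log|w^{-n}p_n(\zeta)|+\tfrac12\log|\phi'(w)|+o(1).
\]
By Proposition \ref{pSz}, $|w^{-n}p_n(\zeta)|^2\to O_-(\infty)/|O_-(w)|$. So (\ref{ulim}) holds in $\Omega_-$ as well.

The first assertion follows from (\ref{major}) and (\ref{ulim}). The second follows from (\ref{pot}) by dominated convergence, because $\int\Delta b\,dA=0$.
\end{proof}

\subsection{The contribution of a corner}

In this subsection $\gamma$ is as in Theorem \ref{t3}. We reduce $D_n[1]$ to truncated Wiener--Hopf determinants, again with errors controlled only in the Hilbert--Schmidt norm. For the Grunsky coefficients, the appearance of a homogeneous kernel at each corner was found in \cite{JV}.

For a Hilbert--Schmidt operator $X$ put $\Lambda(X)=(\log\det(I+X^*X))^{1/2}$. The function $\sqrt{\log(1+s^2)}$ has Lipschitz constant one. By Mirsky's inequality, the $\ell^2$ distance between the singular values of $X$ and $Y$ is at most $\|X-Y\|_2$. Hence
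\begin{equation}\label{Lam}
|\Lambda(X)-\Lambda(Y)|\le\|X-Y\|_2.
\end{equation}

Let $\Pi_n$ be the projection of $L^2(\T)$ onto the span of $1,\dots,w^{n-1}$, and define
\[
(\cG f)(w)=\frac1{2\pi i}\int_\T\Big(\frac{\sqrt{\phi'(w)}\sqrt{\phi'(v)}}{\phi(v)-\phi(w)}-\frac1{v-w}\Big)f(v)\,dv.
\]
The polynomial part $q_k$ of $\Phi^k\sqrt{\Phi'}$ at infinity is monic of degree $k$. If $w\in\T$ does not correspond to a corner, Cauchy's formula on a level curve, shrunk to $\gamma$, gives
\[
q_k(\phi(w))\sqrt{\phi'(w)}=w^k+(\cG v^k)(w).
\]
Since $q_k-\Phi^k\sqrt{\Phi'}=O(1/z)$, the last term belongs to the range of $Q$. Computing $D_n[1]$ as the Gram determinant of $q_0,\dots,q_{n-1}$, we obtain
\begin{equation}\label{DG}
\log D_n[1]=\Lambda(\cG\Pi_n)^2.
\end{equation}

The model for a corner is as follows. Let $0<\alpha<2$, $\lambda=2-\alpha$ and $\varphi_0(x)=(ix)^\lambda$, with all branches analytic in the lower half-plane. Let $\cM_\alpha$ be the integral operator on $L^2(\R)$ with kernel
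\[
m(x,y)=\frac1{2\pi i}\Big(\frac{\sqrt{\varphi_0'(x)}\sqrt{\varphi_0'(y)}}{\varphi_0(y)-\varphi_0(x)}-\frac1{y-x}\Big).
\]
This kernel is homogeneous of degree $-1$. With $r=|x|+|y|$ it satisfies
\begin{equation}\label{mb}
|m(x,y)|\le C\big(|xy|^{(\lambda-1)/2}r^{-\lambda}+r^{-1}\big).
\end{equation}
Thus $\cM_\alpha$ is bounded, by Schur's test with the function $|y|^{-1/2}$. Let $\mathbf F$ be the unitary Fourier transform with kernel $(2\pi)^{-1/2}e^{-ixt}$. For an interval $J$, let $\Pi_J$ be the projection onto the functions $f$ for which $\mathbf Ff$ is supported in $J$. Let $\chi$ be the characteristic function of $[-\delta,\delta]$, where $\delta>0$.

\begin{lemma}\label{lmodel}
The operator $(\cM_\alpha-\chi\cM_\alpha\chi)\Pi_{[1,\infty)}$ is Hilbert--Schmidt, and
\[
\Lambda(\cM_\alpha\Pi_{[1,n]})^2=\tfrac1{12}\big(\alpha+\alpha^{-1}-2\big)\log n+O(1).
\]
\end{lemma}

\begin{proof}
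Put $\tau(\xi)=\tanh(\pi\xi/\lambda)-\tanh(\pi\xi)$. Inverting the sine transform
\[
\int_0^\infty\frac{\sin\xi u}{\sinh(u/2)}\,du=\pi\tanh\pi\xi
\]
and taking $u=\log(iy)-\log(ix)$, we get
\[
m(x,y)=\frac1{4\pi i}\int_\R\tau(\xi)\,(ix)^{-1/2-i\xi}(iy)^{-1/2+i\xi}\,d\xi.
\]
This holds first for $ix,iy>0$. It extends to all nonzero $x,y$ in the closed lower half-plane, because $\tau(\xi)e^{\pi|\xi|}$ decays exponentially.

In the open half-plane insert $(ix)^{-z}=\Gamma(z)^{-1}\int_0^\infty s^{z-1}e^{-isx}ds$ for both powers, and then pass to the boundary. The result is $\cM_\alpha=\mathbf F\cK\mathbf F$, where $\cK$ has the kernel
\[
\frac1{2\pi i\sqrt{st}}\int_\R\sigma(\xi)\Big(\frac st\Big)^{i\xi}d\xi\quad(s,t>0),\qquad
\sigma(\xi)=\tau(\xi)\cosh\pi\xi,
\]
extended by zero. In the variable $\log t$, the operator $\cK$ is a convolution with symbol $-i\sigma$. Hence $\Lambda(\cM_\alpha\Pi_{[1,n]})^2$ is the logarithm of the Wiener--Hopf determinant with symbol $1+\sigma^2$ on an interval of length $\log n$. The function $\sigma$ is a real Schwartz function. By the Akhiezer--Kac formula \cite{BS},
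\[
\Lambda(\cM_\alpha\Pi_{[1,n]})^2=\frac{\log n}{2\pi}\int_\R\log(1+\sigma^2)\,d\xi+O(1).
\]
Now
\[
1+\sigma(\xi)^2=\frac{\cosh(\pi\xi)\cosh(\pi\alpha\xi/\lambda)}{\cosh^2(\pi\xi/\lambda)},\qquad
\int_\R\log\big(1+e^{-2\pi c|\xi|}\big)\,d\xi=\frac\pi{12c}.
\]
So the coefficient of $\log n$ is $\frac1{24}(1+\lambda/\alpha-2\lambda)=\frac1{12}(\alpha+\alpha^{-1}-2)$.

The operator $\chi\cM_\alpha(1-\chi)$ is Hilbert--Schmidt by (\ref{mb}). For $t>0$, the kernel of $\cM_\alpha\mathbf F^{-1}=\mathbf F\cK$ is a constant multiple of
\[
\int_\R\frac{\tau(\xi)}{\Gamma(1/2-i\xi)}\,(ixt)^{-1/2-i\xi}\,d\xi.
\]
Moving the contour to $\R-i\eps$ with a small $\eps>0$ shows that this is $O(|xt|^{-1/2-\eps})$. It is therefore square integrable over $|x|>\delta$, $t>1$. So $(1-\chi)\cM_\alpha\Pi_{[1,\infty)}$ is Hilbert--Schmidt as well.
\end{proof}

Let the corners be $\phi(e^{i\theta_j})$. Choose $\delta$ so small that the arcs $|\theta-\theta_j|\le2\delta$ are disjoint and shorter than $\pi$. We identify each of them with $[-2\delta,2\delta]$.

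\begin{lemma}\label{llocal}
The operator $\cG-\bigoplus_j\chi\cM_{\alpha_j}\chi$ is Hilbert--Schmidt.
\end{lemma}

\begin{proof}
We have $\phi'\in L^1(\T)$, and $\phi$ continues conformally across $\T$ away from the corners. So the kernel of $\cG$ is square integrable outside any neighborhood of the points $(\theta_j,\theta_j)$. Near such a point put $\varphi(x)=\phi(e^{i(\theta_j+x)})$. The kernel with respect to $dy$ is
\[
\frac{e^{i(y-x)/2}}{2\pi i}\Big(\frac{\sqrt{\varphi'(x)}\sqrt{\varphi'(y)}}{\varphi(y)-\varphi(x)}-\frac1{2\sin((y-x)/2)}\Big).
\]
Lehman's expansion of a conformal map at an analytic corner \cite{Le} may be differentiated termwise. It gives $\varphi'=\varphi_0'e^{\eta}$ near $0$, where $\eta$ is continuous and $\eta'(x)=O(|x|^{\eps-1})$ for some $\eps>0$. The oscillation of $\eta$ between $x$ and $y$ is thus $O(|x-y|r^{\eps-1})$.

Since $0<\lambda<2$, both $|\varphi_0(y)-\varphi_0(x)|$ and the integral of $|\varphi_0'|$ between $x$ and $y$ are comparable to $|x-y|r^{\lambda-1}$. Writing $\varphi(y)-\varphi(x)=\int_x^y\varphi_0'e^\eta$, we obtain for small $r$
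\[
\frac{\sqrt{\varphi'(x)}\sqrt{\varphi'(y)}}{\varphi(y)-\varphi(x)}
=\frac{\sqrt{\varphi_0'(x)}\sqrt{\varphi_0'(y)}}{\varphi_0(y)-\varphi_0(x)}+O\big(|xy|^{(\lambda-1)/2}r^{\eps-\lambda}\big).
\]
This error is locally square integrable. Replacing $2\sin((y-x)/2)$ by $y-x$ and $e^{i(y-x)/2}$ by $1$ causes a further error $O(1+r|m(x,y)|)$. By (\ref{mb}) it is locally square integrable too.
\end{proof}

\section{Proofs of the main results}\label{s6}

\begin{proof}[Proof of Theorem \ref{t1}]
Formula (\ref{main}) is the combination of Theorem \ref{treg} and Proposition \ref{ptrace}. If both domains are Smirnov, then $s_\gamma=0$.

Conversely, suppose that $\int s_\gamma\Delta b\,dA=0$ for all smooth compactly supported $b$. By Weyl's lemma, $s_\gamma$ agrees a.e.\ with a function harmonic in $\C$. Since $s_\gamma\le0$, this function is constant. Hence $|S_+|$ and $|S_-|$ are constant, and so are $S_+$ and $S_-$.
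\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We use the following published facts.
\begin{itemize}
\item[(i)] A Weil--Petersson curve is a chord-arc curve \cite{Bi}, so both of its sides are Smirnov domains \cite[Ch.~7]{Po}.
\item[(ii)] For a quasicircle, $b^+\in H^{1/2}$ if and only if $b^-\in H^{1/2}$, and the two seminorms are equivalent \cite{NS}.
\item[(iii)] Polynomials are dense in the Bergman space of a Jordan domain \cite[Ch.~I]{Ga}.
\item[(iv)] For a Weil--Petersson curve, $D_n[1]\to D_\infty:=\det(I-B^*B)^{-1/2}$ \cite[Thm.~1.3]{Jo2}. There $D_n[1]$ is defined as a limit over level curves. This agrees with our definition because $\phi'\in H^1$.
\end{itemize}
Write $\|b\|_*$ for the norm of $b^-$ in $H^{1/2}$. By (ii) and (iii), the form $\cE$ is bounded in this norm and the harmonic polynomials are dense. For harmonic polynomials, (\ref{wp}) follows from Theorem \ref{t1}, (i) and (iv). We pass to general $b$ by the monotonicity argument that is familiar on the circle (cf.\ \cite{Jo1}).

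Let $b$ be a real harmonic polynomial. The ratio $D_{n+1}[e^b]/D_n[e^b]$ is the minimum of $\|pe^{b/2}\|^2$ over monic $p$ of degree $n$. By Jensen's inequality and subharmonicity,
\[
\log\|pe^{b/2}\|^2\ge b_0^-+\int_\T\log\big(|p\circ\phi|^2|\phi'|\big)\frac{|dw|}{2\pi}\ge b_0^-.
\]
So $e^{-nb_0^-}D_n[e^b]$ increases from $1$ at $n=0$ to its limit $D_\infty e^{\cE(b)}$. In particular $D_n[1]\ge1$. With $X_n(b)=\sum_jb(z_j)-nb_0^-$, this gives
\begin{equation}\label{subg}
\E_ne^{X_n(b)}\le D_\infty e^{\cE(b)}\qquad\text{for all }n.
\end{equation}
By Fatou's lemma, (\ref{subg}) extends to all real $b$ with $\|b\|_*<\infty$. In particular $e^b\in L^1(\gamma)$. From $x^2\le e^x+e^{-x}$ and homogeneity we get $\E_n|X_n(b)|^2\le C\|b\|_*^2$, first for real and then for complex $b$.

Let $b$ and $f$ be complex and lie in a fixed ball for $\|\cdot\|_*$. By the Cauchy--Schwarz inequality and (\ref{subg}),
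\begin{align*}
\big|\E_ne^{X_n(b)}-\E_ne^{X_n(f)}\big|
&\le\E_n\Big[|X_n(b-f)|\big(e^{X_n({\rm Re}\,b)}+e^{X_n({\rm Re}\,f)}\big)\Big]\\
&\le C\|b-f\|_*
\end{align*}
uniformly in $n$. So the limit $\E_ne^{X_n(b)}\to e^{\cE(b)}$ extends from harmonic polynomials to all $b$. Together with (iv) this proves (\ref{wp}).

It remains to identify $\cE$ with the quadratic form in \cite{Jo2}. For real $b$ that form is ${\rm Re}\,\langle(I+\mathbf K)^{-1}\mathbf g,\mathbf g\rangle$, where $\mathbf g=(\sqrt k\,b^-_{-k})_{k\ge1}$ and $\mathbf Ky=B\bar y$. It is bounded, since $\|B\|<1$ for a quasicircle. By density it suffices to take $b=2\,{\rm Re}\,p$, where $p=\sum x_kF_k/\sqrt k$ is a finite combination of Faber polynomials. We have
\[
p(\phi(w))=\sum_{k\ge1}\big(x_kw^k+(Bx)_kw^{-k}\big)/\sqrt k.
\]
Hence $\mathbf g=\bar x+Bx=(I+\mathbf K)\bar x$, and the form equals $\|x\|^2+{\rm Re}\,x^tBx$. By Green's formula, $\frac1\pi\int_{\Omega_+}|p'|^2dA=\|x\|^2-\|Bx\|^2$. Therefore
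\[
\cE(b)=\tfrac12\big(\|x\|^2-\|Bx\|^2\big)+\tfrac12\|\bar x+Bx\|^2=\|x\|^2+{\rm Re}\,x^tBx.
\]
Both forms are extended to complex $b$ bilinearly, so they coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\tilde\chi$ be the characteristic function of $[-2\delta,2\delta]$. The kernels of $\Pi_n$ and $\Pi_{[0,n]}$ are
\[
\frac1{2\pi}\,\frac{e^{in(x-y)}-1}{e^{i(x-y)}-1}\qquad\text{and}\qquad\frac1{2\pi}\,\frac{e^{in(x-y)}-1}{i(x-y)}.
\]
Hence the operators $\chi\Pi_n-\chi\Pi_{[0,n]}\tilde\chi$ on $L^2(\T)$ and $\chi\Pi_{[0,n]}(1-\tilde\chi)$ on $L^2(\R)$ have Hilbert--Schmidt norms bounded in $n$. The operator $\chi\Pi_{[0,1]}$ is also Hilbert--Schmidt.

Put $X_{j,n}=\chi\cM_{\alpha_j}\chi\Pi_{[0,n]}\tilde\chi$. These facts and Lemmas \ref{llocal} and \ref{lmodel} give
\[
\Big\|\cG\Pi_n-\bigoplus_jX_{j,n}\Big\|_2\le C,\qquad
\|X_{j,n}-\cM_{\alpha_j}\Pi_{[1,n]}\|_2\le C.
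\]
The functional $\Lambda^2$ is additive over direct sums. By (\ref{Lam}) and Lemma \ref{lmodel},
\[
\Lambda(\cG\Pi_n)=\Big(\frac{\log n}{12}\sum_j\big(\alpha_j+\alpha_j^{-1}-2\big)\Big)^{1/2}+O(1).
\]
Squaring and using (\ref{DG}) gives the theorem.
\end{proof}

\end{document}
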